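# The Lichnerowicz conjecture for compact homogeneous pseudo-Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact connected pseudo-Riemannian manifold whose conformal group is transitive and essential is conformally flat. No assumption is made on the group, the signature or the fundamental group. In dimension at least three we classify all such manifolds, and all Lie algebras of essential transitive groups.

## 1. Introduction

Let $(M,[g])$ be a compact connected conformal manifold of signature $(p,q)$ and dimension $n=p+q$. Replacing $g$ by $-g$ if necessary, we assume $p\le q$. A group of conformal transformations is *essential* if it preserves no metric in $[g]$.

### Previous results

By Ferrand [Fe] and Obata [O], the only Riemannian $M$ with essential conformal group is the round sphere. D'Ambra and Gromov [DG] asked whether essentiality implies conformal flatness in every signature. Frances [Fr] gave counterexamples for all $2\le p\le q$. The *homogeneous* Lichnerowicz conjecture asks the same question for transitive groups. The best results known to us are the following.

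* Belraouti, Deffaf, Raffed and Zeghib [BDRZ1] treat transitive groups whose noncompact semisimple part is locally isomorphic to a Möbius group $\mathrm{SO}(1,k+1)$. In [BDRZ2] they treat the holomorphic analogue for complex semisimple groups.
* Belraouti, Deffaf and Zeghib [BDZ] obtain conformal flatness when the transitive group is **semisimple**, and deduce the case of simply connected $M$. Their argument uses the classification of real simple Lie algebras, and they remark that it is unclear how to avoid it.
* In Lorentzian signature, the locally homogeneous problem is treated by means of plane waves in [LMZ, Me].

### New results

**Theorem A.** *Let $(M,[g])$ be compact and connected, of any signature and of dimension $n\ge3$. If a group of conformal transformations acts transitively and essentially on $M$, then $M$ is conformally flat.*

This settles the homogeneous conjecture. The proof does not use the classification of simple Lie algebras or any of the results above.

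To state the classification, let $E$ be a real vector space with a quadratic form $Q$ of signature $(p+1,q+1)$. The space of null rays
$$\mathcal E=\{v\ne0: Q(v)=0\}/\mathbb R_{>0}\cong (S^p\times S^q,[-g_{S^p}+g_{S^q}])$$
is the double cover of the Einstein universe $\mathrm{Ein}^{p,q}$. We need two families of dense open subsets of $\mathcal E$. They are real forms of complex examples in [BDRZ2].

* For $E=\mathbb R^m\oplus(\mathbb R^m)^*$ and $Q(y,f)=f(y)$, let $\mathcal A_m\subset\mathcal E$ be defined by $y\neq0$ and $f\ne0$. The group $\mathbb R^*$ acts by $(y,f)\mapsto(\lambda y,\lambda^{-1}f)$.
* For $E=\mathbb R^{2m}\otimes\mathbb R^2=\mathbb R^{2m}\oplus\mathbb R^{2m}$ and $Q(u,v)=\sigma(u,v)$, with $\sigma$ symplectic, let $\mathcal B_m\subset\mathcal E$ be defined by $u\wedge v\ne0$. The group $\mathrm{SL}(2,\mathbb R)$ acts on the factor $\mathbb R^2$.

Each row of the following table gives a simple Lie algebra $\mathfrak s_1\subset\mathfrak{so}(E)$, a connected open set $\Omega\subset\mathcal E$, and a group $C\subset\mathrm O(E)$ commuting with $\mathfrak s_1$.

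| Row | $\mathfrak s_1$ | $E$ | $(p,q)$ | $\Omega$ | $C$ |
|---|---|---|---|---|---|
| 0 | $\mathfrak{so}(1,n+1)$ | $\mathbb R^{1,n+1}$ | $(0,n)$ | a component $S^n$ | $\{1\}$ |
| 1 | $\mathfrak{so}(p+1,q+1)$, $p\ge1$ | $\mathbb R^{p+1,q+1}$ | $(p,q)$ | $\mathcal E$ | $\{\pm1\}$ |
| 2 | $\mathfrak{su}(k,l)$, $1\le k\le l$, $l\ge2$ | $\mathbb C^{k,l}$ | $(2k-1,2l-1)$ | $\mathcal E$ | $\mathrm U(1)$ |
| 3 | $\mathfrak{sp}(k,l)$, $1\le k\le l$ | $\mathbb H^{k,l}$ | $(4k-1,4l-1)$ | $\mathcal E$ | $\mathrm{Sp}(1)$ |
| 4 | split $\mathfrak g_2$ | $\mathbb R^{3,4}$ | $(2,3)$ | $\mathcal E$ | $\{\pm1\}$ |
| 5 | $\mathfrak{so}(3,4)$ | spinors $\mathbb R^{4,4}$ | $(3,3)$ | $\mathcal E$ | $\{\pm1\}$ |
| 6 | $\mathfrak{so}(1,8)$ | spinors $\mathbb R^{8,8}$ | $(7,7)$ | $\mathcal E$ | $\{\pm1\}$ |
| 7 | $\mathfrak{sl}(m,\mathbb R)$, $m\ge3$ | $\mathbb R^m\oplus(\mathbb R^m)^*$ | $(m-1,m-1)$ | $\mathcal A_m$ | $\mathbb R^*$ |
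| 8 | $\mathfrak{sp}(2m,\mathbb R)$, $m\ge2$ | $\mathbb R^{2m}\otimes\mathbb R^2$ | $(2m-1,2m-1)$ | $\mathcal B_m$ | $\mathrm{SL}(2,\mathbb R)$ |

In rows 2 and 3, $C$ acts by scalars. In rows 4–6, $Q$ is any invariant form of the indicated signature. Let $\widetilde\Omega$ be the universal cover of $\Omega$, and let $\widetilde C$ be the group of all lifts to $\widetilde\Omega$ of elements of $C$.

**Theorem B.** *Let a Lie group $G$ with Lie algebra $\mathfrak g$ act faithfully, conformally, transitively and essentially on a compact connected $(M,[g])$ of dimension $n\ge3$. Then, for some row of the table:*

1. *$M$ is conformally diffeomorphic to $\widetilde\Omega/\Gamma$, where $\Gamma$ is a cocompact lattice in $\widetilde C$.*
2. *Under this identification $\mathfrak g=\mathfrak s_1\oplus\mathfrak c$, where $\mathfrak c$ is a subalgebra of $\operatorname{Lie}(C)$ centralized by $\Gamma$. In row 8, $\mathfrak c=0$.*

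*Conversely, for every row and all such $\Gamma$ and $\mathfrak c$, the simply connected group with Lie algebra $\mathfrak s_1\oplus\mathfrak c$ acts conformally, transitively and essentially on the compact manifold $\widetilde\Omega/\Gamma$.*

Thus $\mathfrak g$ is reductive, and its centre has dimension at most one. It has exactly one noncompact simple ideal, and that ideal is already transitive.

**Corollary C.** *The compact connected conformal manifolds of dimension $n\ge3$ with transitive and essential conformal group are exactly the following.*

* **(a)** *The round sphere $S^n$.*
* **(b)** *The quotients of $(\mathbb R\times S^q,-dt^2+g_{S^q})$, $q\geq2$, by $(t,z)\mapsto(t+a,e^{ia}z)$. Here $a>0$ is arbitrary if $q$ is odd, and is an integer multiple of $\pi$ if $q$ is even.*
* **(c)** *The quotients $(S^p\times S^q)/\Gamma$, $2\le p\le q$. Here the factors are the unit spheres of $\mathbb F^k$ and $\mathbb F^l$, with $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$, and $\Gamma$ is a finite group of unit scalars acting diagonally.*
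* **(d)** *The quotients $\widetilde{\mathcal A}_m/\Gamma$, where $\Gamma$ is a lattice in $\mathbb R^*$ if $m\ge4$, and in $\mathbb R\times\mathbb Z/4$ if $m=3$.*
* **(e)** *The quotients $\widetilde{\mathcal B}_m/\Gamma$, where $\Gamma$ is a cocompact lattice in $\mathrm{SL}(2,\mathbb R)$ if $m\ge3$, and in $\mathrm{SL}(2,\mathbb R)\times\mathbb Z$ if $m=2$.*

**Corollary D.** *In Theorem B, suppose that the noncompact semisimple part of $\mathfrak g$ is $\mathfrak{so}(1,k+1)$. Then one of the following holds, and each case occurs:*

* *$M=S^k$;*
* *$k=3$ and $M=(S^3\times S^3)/\Gamma$, with $\Gamma\subset\mathrm{Sp}(1)$ finite;*
* *$k=7$ and $M$ is $S^7\times S^7$ or $\mathrm{Ein}^{7,7}$.*

The last case comes from triality. It is missing from the list in the arXiv version of [BDRZ1, Theorem 1.1], and that classification is also used in [BDZ]. The transitive linear actions in rows 0–6, including this one, are known; see Alt [A].

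In dimension $n\le2$ conformal flatness is automatic. Surfaces are treated in Section 6.

### Method

We start from the algebraic set-up of [BDRZ1]. Lemmas 1 and 2, and the main computation in Lemma 5, are adapted from [BDRZ1, BDZ]; we include their proofs. There are three new steps.

1. The stabilizer of the conformal class of the induced form on $\mathfrak g$ is totally isotropic. This controls the solvable radical (Lemmas 3 and 4).
2. If two members $X,A$ of an $\mathfrak{sl}_2$-triple $(X,A,Y)$ annihilate the Cartan curvature, then so does the third (Lemma 6). This is similar in spirit to the use of rational curves in [BM].
3. After complexification, the classification reduces to that of compact linear groups transitive on spheres.

## 2. Structure of the Lie algebra

In this section $n\geq1$ is arbitrary, and $G$ is a Lie group acting faithfully, conformally, transitively and essentially on $M$. For Theorem A we may take $G=\operatorname{Conf}(M,[g])$, which is a Lie group when $n\ge3$.

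The identity component $G^0$ is transitive. It is also essential. Indeed, a $G^0$-invariant metric in $[g]$ would be unique up to a constant, so $G$ would act on it by homotheties. These would be isometries, since the volume is finite. **We therefore assume that $G$ is connected.**

### Notation

Write a Levi decomposition as $\mathfrak g=(\mathfrak s\oplus\mathfrak s_c)\ltimes\mathfrak r$. Here $\mathfrak r$ is the radical, $\mathfrak s_c$ is compact semisimple, and $\mathfrak s$ is semisimple without compact factors, a priori possibly zero. The ideal $\mathfrak u=[\mathfrak g,\mathfrak r]$ acts by zero on every finite-dimensional simple $\mathfrak g$-module [Bou, §§5–6].

Let $\mathfrak a\subset\mathfrak s$ be a maximal split abelian subspace, with restricted root spaces $\mathfrak s_\alpha$ and coroots $H_\alpha\in\mathfrak a$. Let $\mathfrak n$ be the sum of the positive root spaces for some ordering.

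An $\mathfrak{sl}_2$-triple $(X,A,Y)$ satisfies $[A,X]=2X$, $[A,Y]=-2Y$ and $[X,Y]=A$. Every nonzero $Y\in\mathfrak s_{-\alpha}$ belongs to a triple $(X,H_\alpha,Y)$ with $X\in\mathfrak s_\alpha$ [K, Proposition 6.52]. We use three standard facts about finite-dimensional modules.

* **(S1)** An eigenvector of $A$ killed by $X$ has eigenvalue $\ge0$. If the eigenvalue is $0$, the vector is also killed by $Y$.
* **(S2)** $A$ is diagonalizable with integer eigenvalues. For $j>0$, $Y^j$ maps the $j$-eigenspace onto the $(-j)$-eigenspace.
* **(S3)** In an $\mathfrak s$-module, a vector killed by $\mathfrak a+\mathfrak n$ is killed by $\mathfrak s$.

Fact (S3) follows from (S1), because $\mathfrak s$ has no compact factors and so is generated by its root spaces.

For $X\in\mathfrak g$, let $X_M$ be the corresponding vector field on $M$. For $x\in M$ put
$$b_x(X,Y)=g_x(X_M(x),Y_M(x)).$$
The kernel of $b_x\in S^2\mathfrak g^*$ is the isotropy algebra at $x$. The map $x\mapsto[b_x]\in\mathbb P(S^2\mathfrak g^*)$ is $G$-equivariant. The algebra $\mathfrak g$ acts on forms by
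$$(X\cdot b)(Y,Y')=-b([X,Y],Y')-b(Y,[X,Y']).$$

**Lemma 1.** *For some $x\in M$, the line $\mathbb Rb_x$ is invariant under $\mathfrak t=\mathfrak a+\mathfrak n+\mathfrak u$.*

*Proof.* This is a classical fixed point argument, cf. [V]. On the composition factors of the $\mathfrak g$-module $F=S^2\mathfrak g^*$, the ideal $\mathfrak u$ acts by zero and $\mathfrak a+\mathfrak n$ is triangularizable over $\mathbb R$. Hence $\mathfrak t$ preserves a complete real flag $(F_j)$ of $F$.

Let $\mathcal O=\{[b_x]:x\in M\}$, and take the least $j$ such that $\mathcal O\cap\mathbb P(F_j)\neq\emptyset$. This intersection is a compact subset of the affine space $\mathbb P(F_j)\setminus\mathbb P(F_{j-1})$. It is invariant under $\exp(tX)$ for every $X\in\mathfrak t$.

Along an orbit of $\exp(tX)$, the affine coordinates are finite sums of terms $ct^ke^{\lambda t}$ with $\lambda$ real. Such a function is constant if it is bounded on $\mathbb R$. So every point of the intersection is fixed. ∎

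Fix such a point $x$. Write $b=b_x$, let $H$ be the stabilizer of $x$, and let $P\supset H$ be the stabilizer of $\mathbb Rb$ in $G$. Their Lie algebras are $\mathfrak h=\ker b$ and $\mathfrak p\supset\mathfrak t$. The group $P$ normalizes $\mathfrak h$, so $[\mathfrak p,\mathfrak h]\subset\mathfrak h$.

Define $\chi\in\mathfrak p^*$ and $\mu\in\mathfrak a^*$ by
$$X\cdot b=\chi(X)\,b\quad(X\in\mathfrak p),\qquad \mu=\chi|_{\mathfrak a}.$$
Elements of $\mathfrak n$ and of $\mathfrak u$ act nilpotently, so $\chi$ vanishes on them.

**Lemma 2.** *We have $\mu\ne0$. In particular $\mathfrak s\ne0$.*

*Proof.* The space $P/H$ is closed in $M$, hence compact. So $H/H^0$ is a cocompact lattice in $P/H^0$, and $P/H^0$ is unimodular. Thus every element of $H$ acts on $\mathfrak p/\mathfrak h$ with determinant $\pm1$.

Suppose that $\mu=0$. By (S3), $\mathfrak p$ contains $\mathfrak i=\mathfrak s+\mathfrak u$. This is an ideal of $\mathfrak g$, and $\mathfrak g/\mathfrak i$ is the direct sum of $\mathfrak s_c$ and an abelian algebra. Therefore $\operatorname{Ad}G$ preserves a Euclidean inner product on $\mathfrak g/\mathfrak i$. So elements of $H$ also have determinant $\pm1$ on its quotient $\mathfrak g/\mathfrak p$.

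It follows that $H$ acts on $T_xM=\mathfrak g/\mathfrak h$ by conformal maps of determinant $\pm1$, that is, by isometries. Then $g_x$ extends to a $G$-invariant metric in $[g]$, which is a contradiction. ∎

**Lemma 3.** *We have $b(\mathfrak p,\mathfrak p)=0$ and $[\mathfrak p,\mathfrak u]\subset\mathfrak h$.*

*Proof.* For $X\in\mathfrak p$,
$$\chi(X)\,b(X,X)=(X\cdot b)(X,X)=-2b([X,X],X)=0.$$
Since $\chi\neq0$, the quadratic form $b(X,X)$ vanishes on a dense subset of $\mathfrak p$. Hence $b(\mathfrak p,\mathfrak p)=0$.

Now let $U\in\mathfrak u$, $X\in\mathfrak p$ and $Y\in\mathfrak g$. We have $U\cdot b=0$ and $[U,Y]\in\mathfrak u\subset\mathfrak p$. Therefore
$$b([U,X],Y)=-b(X,[U,Y])=0,$$
and $[U,X]\in\ker b=\mathfrak h$. ∎

**Lemma 4.** *We have $\mathfrak g=\mathfrak s\oplus\mathfrak c$, where $\mathfrak c$ is the centralizer of $\mathfrak s$ in $\mathfrak g$.*

*Proof.* Let $\mathfrak r'=[\mathfrak s,\mathfrak r]\subset\mathfrak u$. Complete reducibility gives $\mathfrak g=\mathfrak s+\mathfrak c+\mathfrak r'$ and $[\mathfrak s,\mathfrak r']=\mathfrak r'$.

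A linear form on $\mathfrak r'$ that vanishes on $[\mathfrak a+\mathfrak n,\mathfrak r']$ is $\mathfrak s$-invariant by (S3), and is therefore zero. Thus
$$\mathfrak r'=[\mathfrak a+\mathfrak n,\mathfrak r']\subset[\mathfrak p,\mathfrak u]\subset\mathfrak h .$$

Both $\mathfrak s$ and $\mathfrak c$ preserve $\mathfrak r'$. So the subalgebra generated by $\mathfrak r'$ is normalized by $\mathfrak s$, $\mathfrak c$ and $\mathfrak r'$. It is thus an ideal of $\mathfrak g$ contained in $\mathfrak h$. Since the action is faithful and transitive, this ideal is zero. ∎

Consequently the nonzero weights of $\mathfrak a$ on $\mathfrak g$ are the roots of $\mathfrak s$, with weight spaces $\mathfrak g_\alpha=\mathfrak s_\alpha$. The identity $A\cdot b=\mu(A)b$ for $A\in\mathfrak a$ gives, for all weights $\alpha,\beta$ including zero,
$$b(\mathfrak g_\alpha,\mathfrak g_\beta)=0\quad\text{unless }\alpha+\beta=-\mu.\tag{1}$$

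Let $Z\in\mathfrak a$ be the multiple of the Killing dual of $\mu$ such that $\mu(Z)=2$. If $\mu$ is a root, then $Z=H_\mu$. Decompose
$$\mathfrak g=\mathfrak g^-\oplus\mathfrak g^0\oplus\mathfrak g^+$$
according to the sign of the eigenvalues of $\operatorname{ad}Z$.

**Lemma 5.** *We have $\mathbb RZ+\mathfrak g^+\subset\mathfrak h$. If $\mu$ is not a root, then also $\mathfrak a\subset\mathfrak h$.*

*Proof.* Applying (S1) to $b$ gives $\mu(H_\alpha)\ge0$ for every positive root $\alpha$. Equivalently, $\alpha(Z)\ge0$ for every positive root. Hence $\mathfrak g^+\subset\mathfrak n$.

If $\mu$ is not a root, then $\mathfrak g_{-\mu}=0$, and (1) gives $\mathfrak a\subset\ker b=\mathfrak h$.

If $\mu$ is a root, take any nonzero $Y\in\mathfrak g_{-\mu}$ and a triple $(X,Z,Y)$ with $X\in\mathfrak g_\mu\subset\mathfrak g^+\subset\mathfrak n$. Then
$$0=(X\cdot b)(Y,Y)=-2b(Z,Y).$$
Together with (1), this gives $Z\in\ker b$.

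So $Z\in\mathfrak h$ in both cases, and $\mathfrak g^+=[Z,\mathfrak g^+]\subset[\mathfrak h,\mathfrak p]\subset\mathfrak h$. ∎

Thus $T_xM=V^-\oplus V^0$, where $V^-$ and $V^0$ are the images of $\mathfrak g^-$ and $\mathfrak g^0$. The flow $\varphi_t=\exp(tZ)$ fixes $x$, and its derivative there is induced by $e^{t\operatorname{ad}Z}$. Since $Z\cdot b=2b$,
$$(\varphi_t^*g)_x=e^{-2t}g_x,\qquad d_x\varphi_t|_{V^0}=\mathrm{id}.\tag{2}$$
In particular $V^0$ is totally isotropic. Hence
$$\dim V^0\le n/2,\qquad n\le2\dim\mathfrak g^-.\tag{3}$$

## 3. Proof of Theorem A

Let $n\ge3$. We recall the properties of the normal conformal Cartan connection [ČS, §1.6]. It is an $\mathfrak{so}(p+1,q+1)$-valued one-form $\omega$ on a principal bundle $\widehat M\to M$. The conformal group acts on $\widehat M$ and preserves $\omega$. The curvature
$$\mathcal K=d\omega+\tfrac12[\omega,\omega]$$
is horizontal, and it vanishes identically if and only if $M$ is conformally flat. For $n\ge4$, its $\mathfrak{co}(p,q)$-component is the Weyl tensor, whose vanishing is also equivalent to conformal flatness.

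For $X\in\mathfrak g$, let $\widehat X$ be the induced vector field on $\widehat M$. Fix $\hat x$ above $x$ and define a linear map
$$\iota:\mathfrak g\to\mathfrak{so}(p+1,q+1),\qquad\iota(X)=\omega_{\hat x}(\widehat X).$$
Invariance of $\omega$ gives $\widehat X(\omega(\widehat Y))=\omega([\widehat X,\widehat Y])$, and hence $d\omega(\widehat X,\widehat Y)=\omega([\widehat X,\widehat Y])$. For a left action, $[\widehat X,\widehat Y]=-\widehat{[X,Y]}$. We obtain the standard identity
$$\mathcal K_{\hat x}(\widehat X,\widehat Y)=[\iota X,\iota Y]-\iota[X,Y].\tag{4}$$

Put
$$\mathcal N=\{X\in\mathfrak g:\ \iota[X,U]=[\iota X,\iota U]\ \text{ for all }U\in\mathfrak g\}.$$
Since $\mathcal K$ is horizontal, (4) shows that $\mathfrak h\subset\mathcal N$.

**Lemma 6.** *The subspace $\mathcal N$ is a subalgebra. If $(X,A,Y)$ is an $\mathfrak{sl}_2$-triple in $\mathfrak g$ with $X,A\in\mathcal N$, then $Y\in\mathcal N$.*

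*Proof.* For $X,X'\in\mathcal N$ and $U\in\mathfrak g$, the Jacobi identity gives
$$\iota[[X,X'],U]=[\iota X,[\iota X',\iota U]]-[\iota X',[\iota X,\iota U]]=[[\iota X,\iota X'],\iota U]=[\iota[X,X'],\iota U].$$
So $\mathcal N$ is a subalgebra.

Let $\mathfrak l$ be the span of the triple. Each of its three defining brackets involves $X$ or $A$, so $\iota|_{\mathfrak l}$ is a Lie algebra homomorphism. Therefore $\operatorname{Hom}(\mathfrak g,\mathfrak{so}(p+1,q+1))$ is a finite-dimensional $\mathfrak l$-module under
$$(L\cdot\phi)(U)=[\iota L,\phi(U)]-\phi([L,U]).$$
An element $L\in\mathfrak l$ lies in $\mathcal N$ exactly when $L\cdot\iota=0$. The vector $\iota$ is killed by $X$ and $A$, so it is killed by $Y$, by (S1). ∎

**Lemma 7.** *We have $\mathfrak g^-\subset\mathcal N$.*

*Proof.* Suppose first that $\mu$ is not a root. Let $\alpha$ be a root with $\alpha(Z)>0$, and let $0\ne Y\in\mathfrak g_{-\alpha}$. In the triple $(X,H_\alpha,Y)$, both $X$ and $H_\alpha$ lie in $\mathfrak h$ by Lemma 5. Hence $Y\in\mathcal N$ by Lemma 6.

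Suppose now that $\mu$ is a root. Choose a triple $(X,Z,Y)$ with $X\in\mathfrak g_\mu$. Lemmas 5 and 6 give $Y\in\mathcal N$. So the subalgebra $\mathcal N$ is stable under $\operatorname{ad}Y$. It contains $\mathfrak g^+$, and therefore contains $\mathfrak g^-$ by (S2). ∎

By (4) and Lemma 7, the curvature at $x$ vanishes whenever one of its two arguments projects into $V^-$.

If $n=3$, then $\dim V^0\le1$ by (3). Hence the two-form $\mathcal K$ vanishes above $x$.

If $n\ge4$, let $W$ be the Weyl tensor of $g$, viewed as a tensor of type $(0,4)$. We have $W_x(v,\cdot,\cdot,\cdot)=0$ for $v\in V^-$. By its symmetries, $W_x$ vanishes whenever any argument lies in $V^-$. Conformal covariance and (2) give $(\varphi_t^*W)_x=e^{-2t}W_x$. Since $d_x\varphi_t$ is the identity on $V^0$, the tensor $W_x$ also vanishes when all four arguments lie in $V^0$. Thus $W_x=0$.

In both cases, transitivity gives the same vanishing at every point. So $M$ is conformally flat. ∎

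## 4. The models

For each row of the table, let $S\subset\mathrm{SO}(E)$ be the connected subgroup with Lie algebra $\mathfrak s_1$.

**Lemma 8.** *For each row the following hold.*

1. *$S$ is transitive on $\Omega$.*
2. *There are $[e]\in\Omega$ and $X\in\mathfrak s_1$ with $Xe=e$.*
3. *$C$ is the centralizer of $\mathfrak s_1$ in $\mathrm O(E)$, except in row 0. There the centralizer is $\{\pm1\}$, and $-1$ exchanges the two components of $\mathcal E$.*
4. *$C$ acts freely and properly on $\Omega$, with compact quotient.*

*Proof.* (1) In rows 0–3, the standard maximal compact subgroup of $S$ is transitive on $\Omega$. In rows 4–6, a maximal compact subgroup acts, up to covering, as follows.

* Row 4: $\mathrm{Sp}(1)^2$ acts on $\operatorname{Im}\mathbb H\oplus\mathbb H$ by $(y,z)\mapsto(a_1y\bar a_1,\,a_2z\bar a_1)$.
* Row 5: $\mathrm{Sp}(1)^3$ acts on $\mathbb H\oplus\mathbb H$ by $(y,z)\mapsto(a_2y\bar a_1,\,a_3z\bar a_1)$.
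* Row 6: $\mathrm{Spin}(8)$ acts on the sum of its two half-spin modules.

In each case the two summands are irreducible and inequivalent. They are therefore $Q$-orthogonal and definite. They have opposite signs, since $S$ is noncompact. So $\mathcal E$ is the product of their unit spheres.

Transitivity is clear in rows 4 and 5. In row 6, the stabilizer of a unit vector in one half-spin module is a copy of $\mathrm{Spin}(7)$. By triality it acts on the other through its spin representation, which is transitive on $S^7$.

In row 7, a pair $(y,f)$ above $\mathcal A_m$ equals $(e_1,e_2^*)$ in a suitable basis. Rescaling $e_3$ makes this basis unimodular. In row 8, Witt's theorem shows that $S$ is transitive on independent pairs $(u,v)$ with $\sigma(u,v)=0$. So in rows 7 and 8, $S$ is transitive even on the cone above $\Omega$.

(2) In rows 7 and 8 this follows from transitivity on the cone. In the other rows, take a nonzero $\mathbb R$-diagonalizable element of $\mathfrak s_1$. It has an eigenvector $e$ with nonzero eigenvalue. This vector is null, and $[e]$ or $[-e]$ lies in $\Omega$. Now rescale the element.

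(3) By Schur's lemma, the commutant of $\mathfrak s_1$ in $\operatorname{End}(E)$ is $\mathbb C$, $\mathbb H$, $\mathbb R\oplus\mathbb R$ and $M_2(\mathbb R)$ in rows 2, 3, 7 and 8 respectively. It is $\mathbb R$ in the other rows. Its elements preserving $Q$ are those stated.

(4) This is clear in rows 0–6. In row 7, let $V_2(\mathbb R^m)$ be the manifold of orthonormal pairs. Using a Euclidean norm, we obtain a diffeomorphism
$$\mathcal A_m\cong V_2(\mathbb R^m)\times\mathbb R,\qquad[y,f]\mapsto\Big(\frac y{|y|},\frac f{|f|},\log\frac{|y|}{|f|}\Big).\tag{5}$$
An element $\lambda\in\mathbb R^*$ multiplies the pair by the sign of $\lambda$, and translates $\mathbb R$ by $2\log|\lambda|$.

In row 8, $\mathcal B_m$ is a principal $\mathrm{SL}(2,\mathbb R)$-bundle over the compact manifold of oriented isotropic two-planes in $\mathbb R^{2m}$. ∎

By part (4), $\widetilde\Omega\to\Omega/C$ is a principal $\widetilde C$-bundle with compact base. We deduce:

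$(*)$ *A subgroup of $\widetilde C$ acts freely and properly discontinuously on $\widetilde\Omega$ with compact quotient if and only if it is a cocompact lattice.*

**Proof of the converse in Theorem B.** By $(*)$, $\widetilde\Omega/\Gamma$ is a compact conformal manifold. The vector fields of $\mathfrak s_1\oplus\mathfrak c$ are complete on $\Omega$. Their lifts to $\widetilde\Omega$ are $\Gamma$-invariant, so they define a conformal action on $\widetilde\Omega/\Gamma$. This action is transitive by Lemma 8(1).

The element $X$ of Lemma 8(2) generates a flow fixing $[e]$. It acts on $T_{[e]}\mathcal E=\operatorname{Hom}(\mathbb Re,e^\perp/\mathbb Re)$ as $e^{-t}$ times an isometry. The same holds at the corresponding fixed points in $\widetilde\Omega/\Gamma$. Hence the action is essential. ∎

## 5. Classification

We now prove the direct part of Theorem B. We keep the notation of Section 2 and put $N=\dim E=n+2\ge5$.

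### Step 1. The developing map

By Theorem A and Liouville's theorem, there are a conformal local diffeomorphism $D:\widetilde M\to\mathcal E$ and a homomorphism $\rho:\operatorname{Conf}(\widetilde M)\to\mathrm O(E)$ with $D\circ\gamma=\rho(\gamma)\circ D$. This identifies $\mathfrak g$ with a subalgebra of $\mathfrak{so}(E)$.

The universal cover $\widetilde G$ is transitive on $\widetilde M$. So $\Omega'=D(\widetilde M)$ is an open $\widetilde G$-orbit. The map $D:\widetilde M\to\Omega'$ is an equivariant local diffeomorphism between homogeneous spaces, and hence a covering.

The deck group $\Gamma=\pi_1(M)$ commutes with $\widetilde G$. Therefore $\rho(\Gamma)$ centralizes $\mathfrak g$ and preserves $\Omega'$. Since $M$ is compact, $\Omega'$ is the union of the $\rho(\Gamma)$-translates of a compact set.

Let $[e]$ be the image under $D$ of a lift of $x$. Since its orbit is open, $\mathfrak ge+\mathbb Re=e^\perp$. We have $Ze\in\mathbb Re$. Moreover $Ze\ne0$, since otherwise $\varphi_t$ would be isometric at $x$, contrary to (2). Hence
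$$\mathfrak g\,e=e^\perp.\tag{6}$$

### Step 2. Reduction to groups transitive on spheres

We use the theorem of Montgomery–Samelson and Borel [MS, Bo]; see also [Be, 7.13].

> A compact connected subgroup of $\mathrm{SO}(N)$ that is transitive on $S^{N-1}$ is conjugate in $\mathrm O(N)$ to one of the following: $\mathrm{SO}(N)$; $\mathrm{SU}(m)$ or $\mathrm U(m)$, with $N=2m$; $\mathrm{Sp}(m)$, $\mathrm{Sp}(m)\mathrm U(1)$ or $\mathrm{Sp}(m)\mathrm{Sp}(1)$, with $N=4m$; $G_2$, with $N=7$; $\mathrm{Spin}(7)$, with $N=8$; $\mathrm{Spin}(9)$, with $N=16$. The last two act by their spin representations, and the others by their standard ones.

Let $\mathfrak z$ be the centralizer of $\mathfrak s$ in $\mathfrak{so}(E)$, and put $\hat{\mathfrak g}=\mathfrak s\oplus\mathfrak z$. By Lemma 4, $\mathfrak g\subset\hat{\mathfrak g}$.

The centralizer of a semisimple subgroup of a complex reductive group is reductive. So $\hat{\mathfrak g}_{\mathbb C}$ is the Lie algebra of a connected reductive algebraic subgroup of $\mathrm{SO}(E_{\mathbb C})$. Let $K$ be a maximal compact subgroup of this subgroup. Then $K$ is connected and $\mathfrak k_{\mathbb C}=\hat{\mathfrak g}_{\mathbb C}$. Since $K$ lies in a maximal compact subgroup of $\mathrm{SO}(E_{\mathbb C})$, it preserves a real form $E'$ of $E_{\mathbb C}$ on which $Q$ is positive definite.

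The set of $v\in E_{\mathbb C}$ with $\dim_{\mathbb C}\hat{\mathfrak g}_{\mathbb C}v\ge N-1$ is Zariski open, and it is nonempty by (6). It therefore meets $E'$. For $v$ in the intersection, $\dim_{\mathbb R}\mathfrak kv=N-1$. So the orbit $Kv$ is open and closed in a sphere of $E'$, and $K$ is transitive on that sphere.

Thus $K$ is in the list above. Since $N\ge5$, we have $m\ge3$ in the unitary cases and $m\ge2$ in the symplectic cases. The algebra $\hat{\mathfrak g}_{\mathbb C}$ then has a unique simple ideal of dimension greater than three. By uniqueness, this ideal is the complexification of an ideal $\mathfrak s_1$ of $\hat{\mathfrak g}$. The only other possible simple ideal is the $\mathfrak{sl}(2,\mathbb C)$ in the case $\mathrm{Sp}(m)\mathrm{Sp}(1)$.

Now $\mathfrak s$ is a nonzero semisimple ideal of $\hat{\mathfrak g}$ without compact factors. It is not $\mathfrak{sl}(2,\mathbb R)$, for then $\dim\mathfrak g^-=1$, and (3) would give $n\le2$. Therefore $\mathfrak s_1\subset\mathfrak s$. In particular $\mathfrak s_1$ is noncompact, and
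$$\mathfrak g=\mathfrak s_1\oplus\mathfrak c_1,\qquad\mathfrak c_1\subset\mathfrak z_1,\tag{7}$$
where $\mathfrak z_1$ is the centralizer of $\mathfrak s_1$ in $\mathfrak{so}(E)$.

### Step 3. Real forms

We go through the possibilities for $(\mathfrak s_1)_{\mathbb C}$ acting on $E_{\mathbb C}$.

*The algebra $\mathfrak{so}(N,\mathbb C)$.* Here $\mathfrak s_1=\mathfrak{so}(E)$, which gives rows 0 and 1.

*The algebra $\mathfrak{sl}(m,\mathbb C)$ on $\mathbb C^m\oplus(\mathbb C^m)^*$.* Here $\mathfrak z_1=\mathbb RJ$, where $J$ acts on the two summands by opposite nonzero scalars. Since $J$ is real, we can normalize it so that $J^2=\pm1$. The algebra $\mathfrak s_1$ is the derived algebra of the centralizer of $J$ in $\mathfrak{so}(E)$.

If $J^2=-1$, then $Q$ is Hermitian for $J$, and we obtain row 2. If $J^2=1$, the two eigenspaces of $J$ are totally isotropic and dual to each other, and we obtain row 7.

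*The algebra $\mathfrak{sp}(2m,\mathbb C)$ on $\mathbb C^{2m}\otimes\mathbb C^2$.* The commutant of $\mathfrak s_1$ in $\operatorname{End}(E)$ is $\mathbb R\oplus\mathfrak z_1$. It is a real form of $M_2(\mathbb C)$, so it is $\mathbb H$ or $M_2(\mathbb R)$. The algebra $\mathfrak s_1$ is the centralizer of $\mathfrak z_1$ in $\mathfrak{so}(E)$.

In the first case the imaginary quaternions are skew-adjoint. So $Q$ is quaternionic Hermitian, and we obtain row 3. In the second case $E=\mathbb R^{2m}\otimes\mathbb R^2$ as a module over $\mathfrak z_1=\mathfrak{sl}(2,\mathbb R)$. The invariant symmetric form is the tensor product of a symplectic form and the area form, and we obtain row 8.

*The algebras $\mathfrak g_2$, $\mathfrak{spin}_7$ and $\mathfrak{spin}_9$.* Here $E$ is absolutely irreducible. It is therefore determined by its complexification, and $Q$ is determined up to a scalar. Moreover $\mathfrak g=\mathfrak s_1$ and $\rho(\Gamma)\subset\{\pm1\}$.

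The only noncompact real form of $\mathfrak g_2$ is the split one, which gives row 4. For $k+l$ odd, the spin module of $\mathfrak{so}(k,l)$ is real exactly when $k-l\equiv\pm1\pmod 8$. This leaves $\mathfrak{so}(3,4)$, $\mathfrak{so}(1,8)$ and $\mathfrak{so}(4,5)$. The first two give rows 5 and 6.

It remains to exclude $\mathfrak{so}(4,5)$. Since $\rho(\Gamma)$ is finite, the open orbit $\Omega'$ would be compact. Then $\widetilde G$ would be transitive on the connected $14$-dimensional manifold of null lines in $E$. But $\mathfrak{so}(4,5)$ is split, so $E$ has a real highest weight line. This line is null, and its orbit is the variety of pure spinors, which has dimension $10$. This is a contradiction.

### Step 4. Conclusion

The pair $(\mathfrak s_1,E)$ is thus in the table. By (7) and Lemma 8, the image of $\widetilde G$ in $\mathrm O(E)$ lies between $S$ and $S\cdot C^0$. Hence $\Omega$ is a $\widetilde G$-orbit.

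In rows 1–8, $\Omega$ is dense in $\mathcal E$, so it meets the open orbit $\Omega'$ and equals it. In row 0, we arrange $\Omega'=\Omega$ by replacing $D$ with $-D$ if necessary.

The covering $D$ now identifies $\widetilde M$ with $\widetilde\Omega$. By Lemma 8(3), $\rho(\Gamma)\subset C$, so $\Gamma\subset\widetilde C$. By $(*)$, $\Gamma$ is a cocompact lattice. It centralizes $\mathfrak c_1\subset\operatorname{Lie}(C)$.

In row 8, $\Gamma\cap\widetilde C^0$ is a lattice in a connected group with Lie algebra $\mathfrak{sl}(2,\mathbb R)$. By the Borel density theorem it centralizes no nonzero element of this algebra. So $\mathfrak c_1=0$. In the other rows, $\operatorname{Lie}(C)$ is compact or abelian. Hence $\mathfrak s=\mathfrak s_1$ and $\mathfrak c=\mathfrak c_1$ in all cases. This proves Theorem B. ∎

### Proof of Corollary C

It suffices to compute $\widetilde C$ in each row. Row 0 gives (a).

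In rows 1–6 with $p\ge2$, the manifold $\Omega=S^p\times S^q$ is simply connected and $\widetilde C=C$ is compact. This gives (c).

The case $p=1$ occurs only in rows 1 and 2. There $\widetilde\Omega=\mathbb R\times S^q$, and $\widetilde C$ consists of the maps $(t,z)\mapsto(t+a,e^{ia}z)$. We have $a\in\pi\mathbb Z$ in row 1 and $a\in\mathbb R$ in row 2. This gives (b).

By (5), $\mathcal A_m$ is simply connected for $m\ge4$, and $\mathcal A_3\cong\mathrm{SO}(3)\times\mathbb R$. On $\mathrm{SO}(3)$, the element $-1\in C$ acts as right multiplication by a half-turn. Its lifts to $S^3$ have order four. So $\widetilde C=\mathbb R\times\mathbb Z/4$ for $m=3$. This gives (d).

For $\mathcal B_m$, identify $\mathbb R^{2m}$ with $\mathbb C^m$ so that $\sigma$ is the imaginary part of the Hermitian product. Real Gram–Schmidt orthonormalization is a deformation retraction of $\mathcal B_m$ onto the complex Stiefel manifold $\mathrm U(m)/\mathrm U(m-2)$. This manifold is simply connected for $m\ge3$.

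For $m=2$ it is $\mathrm U(2)$. The universal cover of $\mathcal B_2$ is then obtained by choosing a real value of $\arg\det_{\mathbb C}(u,v)$. This determinant is invariant under $C=\mathrm{SL}(2,\mathbb R)$, so $\widetilde C=\mathrm{SL}(2,\mathbb R)\times\mathbb Z$. This gives (e). ∎

### Proof of Corollary D

The algebras of real rank one in the table are those of rows 0 and 6, together with $\mathfrak{su}(1,l)$ for $l\ge2$ and $\mathfrak{sp}(1,l)$ for $l\ge1$. For $l\ge2$ the last two have nonreduced restricted root systems, so they are not Möbius algebras. Finally $\mathfrak{sp}(1,1)\cong\mathfrak{so}(1,4)$. Now apply Theorem B. ∎

## 6. Surfaces

For completeness we also recover the two-dimensional part of [BDRZ1, Theorem 1.1], without any hypothesis on the Levi factor.

**Proposition 9.** *Let a finite-dimensional Lie group act faithfully, conformally, transitively and essentially on a compact connected surface $M$. Then either $M$ is the round sphere, or $\widetilde M$ is conformal to the universal cover $(\mathbb R^2,[du\,dv])$ of $\mathrm{Ein}^{1,1}$.*

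*Proof.* On a closed surface other than $S^2$, each Riemannian conformal class contains a unique metric of constant curvature and unit area. This metric is invariant under the conformal group. So the Riemannian case follows from uniformization.

In the Lorentzian case, null coordinates near $x$ embed $\mathfrak g$ in the sum of two copies of the algebra of germs of vector fields on a line. The two projections $\mathfrak g_1$ and $\mathfrak g_2$ of $\mathfrak g$ are finite-dimensional and transitive. By Lie's classification of such algebras, each is isomorphic to a subalgebra of $\mathfrak{sl}(2,\mathbb R)$.

By Lemmas 2 and 4, $\mathfrak g=\mathfrak s'\oplus\mathfrak c'$, where $\mathfrak s'$ is a simple ideal and $\mathfrak c'$ is its centralizer. We may assume that $\mathfrak s'$ projects nontrivially to $\mathfrak g_1$. It then projects isomorphically onto $\mathfrak g_1\cong\mathfrak{sl}(2,\mathbb R)$, and $\mathfrak c'$ projects trivially to $\mathfrak g_1$.

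If $\mathfrak s'$ also projected nontrivially to $\mathfrak g_2$, we would have $\mathfrak c'=0$ and $\dim\mathfrak h=1$. This contradicts Lemma 5, which gives $\dim\mathfrak h\ge2$. So $\mathfrak g=\mathfrak g_1\oplus\mathfrak g_2$, and $\mathfrak h$ splits accordingly. Hence $\widetilde M$ is a product of two simply connected one-dimensional homogeneous spaces, and both factors are null. ∎
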